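\documentclass[10pt]{article}
\usepackage{latexsym,amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title{\textbf{Generators for analytic derived categories and the algebraic dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which proper analytic spaces satisfy the generation theorem of Bondal and Van den Bergh. The bounded coherent derived category of a compact complex space has a classical generator if and only if the space is algebraic, and otherwise it cannot be generated by fewer than $2^{\aleph_0}$ objects. For a proper rigid space, in any characteristic, a generator exists if and only if every subvariety is Moishezon. This removes the smoothness assumptions, on the space and on the category, from the algebraization criterion of To\"en and Vaqui\'e. Both statements follow from a sharp bound: at a very general point, the support of any complex built from a given one has codimension at most the algebraic dimension. We also prove that the perfect complexes on a compact complex space $X$, twisted by a class $\alpha\in H^{2}(X,\OO_X^{*})$, have a generator exactly when the pair $(X,\alpha)$ is algebraic.
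\end{abstract}

\tableofcontents

\section*{Introduction}

A. Bondal and M. Van den Bergh proved in \cite{bv} that the category of perfect complexes on a quasi-compact and quasi-separated scheme has a \emph{generator}: an object from which all others are obtained by finitely many shifts, cones and retracts. The same holds for the bounded coherent derived category of a variety \cite{ro}, and for perfect complexes twisted by any class in $H^{2}_{et}(X,\Gm)$ \cite{to}. These theorems allow one to describe an algebraic variety, for homological purposes, by a single dg-algebra.

It was already observed in \cite{bv} that analytic spaces behave differently, since the derived category of a compact surface without curves is not saturated. B. To\"en and M. Vaqui\'e then proved in \cite{tv} that a compact complex manifold is algebraic if and only if its dg-category of perfect complexes is saturated in the dg sense. Properness being automatic, their hypothesis has two parts: a generator exists, and its dg-algebra of endomorphisms is homologically smooth. Their proof uses the second part. This leaves open the more basic question of which compact spaces have a generator at all, that is, whether a single dg-algebra can ever describe a non-algebraic space. It also leaves aside singular spaces, whose categories of perfect complexes are not smooth.

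The purpose of this paper is to answer that question. We work over a field $k$ which is either $\C$ or complete for a non-trivial non-archimedean absolute value. An irreducible reduced proper analytic space $Z$ has an \emph{algebraic dimension} $a(Z)\leq \dim Z$, the transcendence degree of its field of meromorphic functions. It is \emph{Moishezon} when $a(Z)=\dim Z$.

\begin{thm}\label{ti1}\emph{(See theorems \ref{t2} and \ref{t3})}
For a proper analytic space $X$ over $k$, the following conditions are equivalent.
\begin{enumerate}
\item The bounded coherent derived category $D^{b}(X)$ has a generator.
\item It is generated by a set of objects of cardinality less than that of $k$.
\item Every subvariety of $X$ is Moishezon.
\end{enumerate}
When $k=\C$, they hold if and only if $\Perf(X)$ has a generator, and if and only if $X$ is the analytification of a proper algebraic space.
\end{thm}

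The space may be singular or non-reduced, no K\"ahler condition is imposed, and conditions $(1)$ and $(2)$ involve only the abstract triangulated category. The theorem is the extreme case of a quantitative statement. We write $\langle\GG\rangle$ for the thick subcategory generated by a set of objects $\GG$.

\begin{thm}\label{ti2}\emph{(See theorem \ref{t1} and proposition \ref{p3})}
Let $X$ be irreducible, reduced and proper, and let $\GG\subset D^{b}(X)$ be countable. There is a countable union $X'$ of nowhere dense closed analytic subsets of $X$ such that
$$\dim_{x}\Supp(E)\geq \dim X-a(X)$$
for all $E\in\langle\GG\rangle$ and all $x\in \Supp(E)\setminus X'$. For a suitable $\GG$ with one element, equality is attained at every point of a dense Zariski open subset.
\end{thm}

The algebraic dimension therefore measures exactly how finely one can cut $X$ starting from a single complex. For example, let $X$ be a non-algebraic elliptic K3 surface. One complex generates the structure sheaves of all the fibres of the elliptic fibration. However, the points whose structure sheaves are generated by a given complex always lie on countably many curves.

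Our last result is the analytic converse of the twisted generation theorem of \cite{to}.

\begin{thm}\label{ti3}\emph{(See theorem \ref{t3})}
Let $X$ be a compact complex space and $\alpha\in H^{2}(X,\OO_X^{*})$. The category $\Perf(X,\alpha)$ has a generator if and only if $X$ is the analytification of a proper algebraic space $\XX$ and $\alpha$ comes from $H^{2}_{et}(\XX,\Gm)$.
\end{thm}

The proof of theorem \ref{ti2} is elementary and has two steps. In the first we put the objects of $\langle\GG\rangle$ into families. Replacing $E$ by $E\oplus E[1]$ does not change the support and removes the need for retracts. What remains are iterated cones, and these fit into countably many families over affine \emph{algebraic} varieties. In the second step we look at the equations of the supports in one such family. They are polynomial in the parameters, of bounded degree, and so they form a coherent subsheaf of a \emph{trivial} vector bundle on $X$. Such a subsheaf is generically described by global meromorphic functions, and the supports are then unions of level sets of these functions.

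\bigskip

\textbf{Related works:} The closest earlier result is the theorem of \cite{tv} recalled above. Its proof maps $X$ to the moduli stack of objects of a saturated dg-category, an approach which has been carried over to rigid geometry by M. Montagnani \cite{mo}. The idea that the objects of a finitely generated category have algebraic moduli is thus due to To\"en and Vaqui\'e. We use it in a weaker form, which needs no smoothness: we only ask for parameter spaces, and we obtain them from the twisted complexes of \cite{bk}. The device $E\oplus E[1]$ goes back to Thomason and Neeman \cite{tt,ne}, and is used in \cite{bv,to} to glue generators. Producing meromorphic functions from a subsheaf of a trivial bundle is classical, see \cite{ue}.

Coherent sheaves and derived categories of manifolds with very few subvarieties are studied in \cite{ve,og}. On the algebraic side, Ito and Olander \cite{io} relate generation by the powers of a line bundle to positivity on all subvarieties, a condition similar in form to $(3)$ of theorem \ref{ti1}. Finally, our generators are often called \emph{classical}. For the weaker notion defined by the vanishing of an orthogonal, see \cite{pi} and remark \ref{r1}.

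\section{Algebraic families of complexes}

\subsection{Conventions}

An analytic space is a Hausdorff complex space if $k=\C$, and a rigid space otherwise. In the first case proper means compact. In the second, points are the classical points, whose residue fields $k(x)$ are finite over $k$. In both cases $|k|\geq 2^{\aleph_0}$. A \emph{subvariety} is an irreducible reduced closed analytic subspace. We use freely the standard theory of proper maps: coherence of direct images, Stein factorization, dimensions of fibres and GAGA. See \cite{gr,ue} in the complex case and \cite{bgr,ki,co,bo} in the rigid case.

Throughout, $X$ is a proper analytic space. If $k=\C$ we also fix a class $\alpha\in H^{2}(X,\OO_X^{*})$, represented by a cocycle. In the rigid case $\alpha$ is always trivial. The category of $\alpha$-twisted $\OO_X$-modules has enough injectives, and is locally equivalent to the category of $\OO_X$-modules \cite{ca}. Inside its derived category, $D^{b}(X,\alpha)$ consists of the complexes with bounded coherent cohomology and $\Perf(X,\alpha)$ of the perfect ones. The support of a complex is the union of the supports of its cohomology sheaves. Local Ext sheaves between objects of $D^{b}(X,\alpha)$ are coherent and untwisted, so all the spaces $\mathrm{Ext}^{i}(E,F)$ are finite dimensional.

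By a \emph{chart} $K$ we mean an affinoid open subset in the rigid case. In the complex case we mean the compact intersection of a local model of $X$ with a closed polydisc, small enough for $\alpha$ to be trivialized on a neighbourhood. Put $A=\Gamma(K,\OO_X)$. The following facts are standard (see \cite{fr} for the noetherian property over $\C$).
\begin{itemize}
\item The ring $A$ is noetherian, and $A\to\OO_{X,x}$ is flat for $x\in K$.
\item A coherent sheaf $F$ has no higher cohomology on $K$, the module $\Gamma(K,F)$ is finite over $A$, and $\Gamma(K,F)\otimes_{A}\OO_{X,x}\simeq F_{x}$.
\end{itemize}
The space $X$ has a finite cover by charts. By this we mean an admissible cover in the rigid case, and a cover by the interiors in the complex case.

For every $x\in X$ there is an object of $\Perf(X,\alpha)$ with support $\{x\}$. Indeed, take the Koszul complex on equations of $x$ in a small neighbourhood $U$, and then its derived direct image under $U\subset X$.

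\subsection{Parametrizing a thick subcategory}

Let $G_{1},\dots,G_{r}$ be bounded below complexes of injective twisted modules, with bounded coherent cohomology. We put
$$G=\bigoplus_{a}G_{a},\qquad \mathfrak{n}=\bigoplus_{a<b}\Hom^{\bullet}(G_{a},G_{b})\subset \Hom^{\bullet}(G,G).$$

\begin{df}\label{d1}
\emph{Let $S=\mathrm{Spec}\,R$ be an affine scheme of finite type over $k$. An} algebraic family \emph{over $S$ consists of complexes $G_{1},\dots,G_{r}$ as above and an element $q\in\mathfrak{n}^{1}\otimes_{k}R$ with $dq+q^{2}=0$. Its} member \emph{at $s\in S(k)$ is the complex}
$$E_{s}=(G,d+q(s)).$$
\end{df}

The subcomplexes $\bigoplus_{b\geq a}G_{b}$ filter $E_{s}$ with quotients $G_{a}$, so $E_{s}$ belongs to $D^{b}(X,\alpha)$. The tensor product in the definition is the algebraic one, with no completion.

\begin{prop}\label{p1}
Let $\kappa$ be an infinite cardinal and $\GG$ a set of at most $\kappa$ objects of $D^{b}(X,\alpha)$. There is a set of at most $\kappa$ algebraic families such that, for every $E\in\langle\GG\rangle$, the object $E\oplus E[1]$ is isomorphic to a member of one of them.
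\end{prop}

\textit{Proof:} Replace the objects of $\GG$ by bounded below injective resolutions. We first choose subcomplexes
$$\Hom_{0}(F,F')\subset\Hom^{\bullet}(F,F'),\qquad F,F'\in\GG,$$
of dimension at most $\kappa$, containing the identities and stable under composition, such that the inclusions are quasi-isomorphisms. To do so, start with the identities and with cocycles representing bases of the Ext groups. Then repeat the following two operations countably many times.
\begin{itemize}
\item Take the smallest system of subcomplexes which is stable under composition and contains the elements chosen so far.
\item In each of these subcomplexes, choose a homogeneous basis of the space of elements which are coboundaries in $\Hom^{\bullet}(F,F')$, and adjoin a primitive of each basis vector.
\end{itemize}
The union has the required properties. Shifting $F$ or $F'$ only changes the grading of $\Hom^{\bullet}(F,F')$ and the sign of its differential, so $\Hom_{0}$ is also defined between shifts of objects of $\GG$.

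Call a complex \emph{special} if it has the form $(G,d+q)$, where each $G_{a}$ is a shift of an object of $\GG$ and $q\in\mathfrak{n}^{1}$ has its entries in $\Hom_{0}$. A shift of a special complex is special. Let $P$ and $P'$ be special. The matrices with entries in $\Hom_{0}$ form a subcomplex of $\Hom^{\bullet}(P,P')$. The filtrations of $P$ and $P'$ induce finite filtrations of both complexes, and the inclusion is a quasi-isomorphism on the graded pieces. It is therefore a quasi-isomorphism. As $P'$ is a bounded below complex of injectives, every morphism $P\to P'$ in the derived category is represented by a chain map with entries in $\Hom_{0}$. The cone of such a map is special, the summands of $P[1]$ being listed first. Hence the objects isomorphic to special complexes form a full triangulated subcategory $\mathcal{T}$ containing $\GG$.

The direct summands of objects of $\mathcal{T}$ form a thick subcategory. So for $E\in\langle\GG\rangle$ there is $E'$ with $E\oplus E'\in\mathcal{T}$. The cone of the endomorphism $0\oplus\mathrm{id}$ of $E\oplus E'$ is $E\oplus E[1]$, which thus lies in $\mathcal{T}$.

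It remains to count. Fix homogeneous bases of the complexes $\Hom_{0}$. Choose a finite sequence $G_{1},\dots,G_{r}$ of shifts of objects of $\GG$, and finitely many basis vectors $q_{1},\dots,q_{n}$ lying in $\mathfrak{n}^{1}$. There are at most $\kappa$ such choices. For $q=\sum t_{i}q_{i}$, the condition $dq+q^{2}=0$ is a finite system of polynomial equations in the $t_{i}$. It defines a closed subscheme $S\subset\mathbb{A}^{n}_{k}$ carrying an algebraic family. Every special complex is a member of one of these families.
\hfill $\Box$

\subsection{Equations for the support}

\begin{prop}\label{p2}
Consider an algebraic family over $S=\mathrm{Spec}\,R$. There exist a finite dimensional subspace $V\subset R$ and a coherent subsheaf $\mathcal{N}\subset\OO_{X}\otimes_{k}V$ such that, for every $s\in S(k)$, the support of $E_{s}$ is the zero locus of the composite
$$\mathcal{N}\longrightarrow\OO_{X}\otimes_{k}V\stackrel{ev_{s}}{\longrightarrow}\OO_{X}.$$
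\end{prop}

\textit{Proof:} For $x\in X$ consider the noetherian ring $R_{x}=\OO_{X,x}\otimes_{k}R$. After trivializing $\alpha$ near $x$ we have a complex of $R_{x}$-modules
$$M_{x}=(G_{x}\otimes_{k}R,\ d+q).$$
It has a finite filtration with quotients $(G_{a})_{x}\otimes_{k}R$. Its total cohomology $H^{*}(M_{x})$ is therefore a finite $R_{x}$-module. Let $I_{x}\subset R_{x}$ be the annihilator of this module. Two trivializations of $\alpha$ differ by a line bundle, so $I_{x}$ does not depend on the one chosen.

Let $s\in S(k)$, and let $\mathfrak{p}$ be the kernel of the surjection $R_{x}\to k(x)$ given by evaluation at $(x,s)$. We claim that
\begin{equation}\label{e1}
x\in\Supp(E_{s})\quad\Longleftrightarrow\quad I_{x}\subset\mathfrak{p}.
\end{equation}
The filtration shows that $M_{x}\otimes^{\LL}_{R}k(s)$ is computed by the ordinary tensor product, which is $(E_{s})_{x}$. Since $R_{x}$ is flat over $R$ we obtain
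$$M_{x}\otimes^{\LL}_{R_{x}}k(x)\simeq (E_{s})_{x}\otimes^{\LL}_{\OO_{X,x}}k(x).$$
Apply Nakayama's lemma to the highest non-zero cohomology module. The left hand side is non-zero exactly when $(M_{x})_{\mathfrak{p}}$ is not acyclic, that is when $I_{x}\subset\mathfrak{p}$. The right hand side is non-zero exactly when $(E_{s})_{x}$ is not acyclic. This proves (\ref{e1}).

We now let $x$ vary in a chart $K$, with ring $A$. The complex
$$M_{K}=(\Gamma(K,G)\otimes_{k}R,\ d+q)$$
is filtered with quotients $\Gamma(K,G_{a})\otimes_{k}R$. Since $G_{a}$ is a bounded below complex of injectives and coherent sheaves are acyclic on $K$, we have $H^{i}(\Gamma(K,G_{a}))=\Gamma(K,\mathcal{H}^{i}(G_{a}))$. It follows that $H^{*}(M_{K})$ is a finite module over the noetherian ring $A\otimes_{k}R$, and that
$$M_{K}\otimes_{A}\OO_{X,x}\longrightarrow M_{x}$$
is a quasi-isomorphism for $x\in K$. Let $I_{K}$ be the annihilator of $H^{*}(M_{K})$. Annihilators of finite modules commute with flat base change, so $I_{x}=I_{K}\otimes_{A}\OO_{X,x}$.

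Fix a finite cover of $X$ by charts. Each $I_{K}$ is finitely generated. We can thus choose one finite dimensional subspace $V\subset R$ such that, for all the charts of the cover, the ideal $I_{K}$ is generated by
$$N_{K}=I_{K}\cap(A\otimes_{k}V).$$
This is a finite $A$-module, and by flatness
$$N_{K}\otimes_{A}\OO_{X,x}=I_{x}\cap(\OO_{X,x}\otimes_{k}V).$$
The right hand side is independent of $K$. A coherent subsheaf is determined by its stalks, so the $N_{K}$ glue to a coherent subsheaf $\mathcal{N}\subset\OO_{X}\otimes_{k}V$. The stalk $\mathcal{N}_{x}$ generates the ideal $I_{x}$, and the proposition follows from (\ref{e1}).
\hfill $\Box$

\section{Supports and the algebraic dimension}

\subsection{A lower bound for the dimension of supports}

\begin{lem}\label{l1}
Consider an algebraic family over $S$ and a subvariety $Z\subset X$. There is a dense Zariski open subset $U\subset Z$ such that, for all $s\in S(k)$ and all $x\in U\cap\Supp(E_{s})$,
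$$\dim_{x}(Z\cap\Supp(E_{s}))\geq\dim Z-a(Z).$$
\end{lem}

\textit{Proof:} Take $V$ and $\mathcal{N}$ as in proposition \ref{p2}, and let $Q$ be the restriction of $(\OO_{X}\otimes_{k}V)/\mathcal{N}$ to $Z$. As $Z$ is reduced and irreducible, $Q$ is locally free of some rank $\rho$ on a dense Zariski open subset. We can order a basis $e_{1},\dots,e_{n}$ of $V$ so that the map
$$(e_{1},\dots,e_{\rho}):\OO_{Z}^{\rho}\longrightarrow Q$$
is an isomorphism near some point, hence on a dense Zariski open subset $U$. Its kernel and cokernel are coherent with nowhere dense support, so it becomes an isomorphism after tensoring with the sheaf of meromorphic functions. There are thus unique meromorphic functions $f_{ij}$ on $Z$, holomorphic on $U$, such that
$$e_{i}=\sum_{j\leq\rho}f_{ij}e_{j}\quad\mbox{in } Q|_{U}\qquad(i>\rho).$$
For $x\in U$, the image of $\mathcal{N}_{x}$ in $k(x)\otimes_{k}V$ is the kernel of the map to $Q\otimes k(x)$. This kernel is spanned by the vectors $e_{i}-\sum_{j}f_{ij}(x)e_{j}$. By proposition \ref{p2},
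\begin{equation}\label{e2}
U\cap\Supp(E_{s})=\Big\{x\in U\ :\ e_{i}(s)=\sum_{j\leq\rho}f_{ij}(x)\,e_{j}(s)\ \mbox{ for all } i>\rho\Big\}.
\end{equation}

Let $B$ be the spectrum of the $k$-algebra generated by the $f_{ij}$. It is an integral affine scheme of dimension at most $a(Z)$, and we have a morphism $f:U\to B^{an}$. By (\ref{e2}), the set $U\cap\Supp(E_{s})$ is the preimage of a closed subset of $B^{an}$. It therefore contains the fibre of $f$ through each of its points $x$. The dimension inequality for the local homomorphism $\OO_{B^{an},f(x)}\to\OO_{Z,x}$ shows that this fibre has dimension at least $\dim Z-\dim B$ at $x$.
\hfill $\Box$ \\

The open set $U$ does not depend on $s$. This is what allows us to treat all the objects of a thick subcategory at once.

\begin{thm}\label{t1}
Let $\kappa$ be an infinite cardinal, $\GG$ a set of at most $\kappa$ objects of $D^{b}(X,\alpha)$, and $Z\subset X$ a subvariety. There is a union $Z'$ of at most $\kappa$ nowhere dense closed analytic subsets of $Z$ such that
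$$\dim_{x}(Z\cap\Supp(E))\geq\dim Z-a(Z)$$
for all $E\in\langle\GG\rangle$ and all $x\in(Z\setminus Z')\cap\Supp(E)$.
\end{thm}

\textit{Proof:} Apply lemma \ref{l1} to each of the families of proposition \ref{p1}, and let $Z'$ be the union of the sets $Z\setminus U$. The conclusion follows because $E$ and $E\oplus E[1]$ have the same support.
\hfill $\Box$ \\

The next lemma shows that $Z'\neq Z$ as soon as $\kappa<|k|$.

\begin{lem}\label{l2}
A subvariety $Z$ is not a union of fewer than $|k|$ nowhere dense closed analytic subsets.
\end{lem}

\textit{Proof:} Let $m=\dim Z$. It is enough to prove the statement for the unit polydisc of dimension $m$. Over $\C$, this is because $Z$ contains an open polydisc. In the rigid case, an affinoid open subset of $Z$ has a finite surjection onto the closed polydisc, and the images of the given subsets are closed analytic of dimension less than $m$.

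For the polydisc we use induction on $m$, the case $m=0$ being clear. There are $|k|$ slices $\{z_{m}=c\}$ with $c\in k$. A proper closed analytic subset contains at most countably many of them, since each slice it contains is one of its irreducible components. As $k$ is uncountable, some slice is contained in none of the given subsets. We apply the induction hypothesis to that slice.
\hfill $\Box$

\begin{cor}\label{c1}
Let $\GG\subset D^{b}(X,\alpha)$ have cardinality less than $|k|$, and assume that $\langle\GG\rangle$ contains $\Perf(X,\alpha)$. Then every subvariety of $X$ is Moishezon. Moreover, some finite direct sum of objects of $\GG$ has support $X$.
\end{cor}

\textit{Proof:} Let $Z$ be a subvariety, and apply theorem \ref{t1} with $\kappa=\max(|\GG|,\aleph_{0})$. By lemma \ref{l2} there is a point $x\in Z\setminus Z'$. A perfect complex with support $\{x\}$ then gives $0\geq\dim Z-a(Z)$.

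The same perfect complexes show that the supports of the objects of $\GG$ cover $X$. By lemma \ref{l2}, each of the finitely many irreducible components of $X$ is contained in one of these supports.
\hfill $\Box$

\subsection{Sharpness of the bound}

Let $Z$ be a subvariety, let $a=a(Z)$, and let $f_{1},\dots,f_{a}$ be algebraically independent meromorphic functions on $Z$. Blowing up the fractional ideals $\OO_{Z}+\OO_{Z}f_{i}$ gives proper maps
\begin{equation}\label{e3}
Z\stackrel{p}{\longleftarrow}\widetilde{Z}\stackrel{f}{\longrightarrow}(\PP^{1})^{a},
\end{equation}
where $\widetilde{Z}$ is irreducible and reduced, and $p$ is an isomorphism over a dense Zariski open subset. The image of $f$ is closed analytic, hence algebraic. It lies in no hypersurface, because the $f_{i}$ are algebraically independent. So $f$ is surjective, and its fibres over a dense Zariski open subset have pure dimension $\dim Z-a$.

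\begin{prop}\label{p3}
There exist $G\in D^{b}(X)$ with support in $Z$ and a dense Zariski open subset $U\subset Z$ with the following property. For each $x\in U$, some $E\in\langle G\rangle$ satisfies $x\in\Supp(E)$ and $\dim_{x}\Supp(E)=\dim Z-a(Z)$.
\end{prop}

\textit{Proof:} Let $L$ be the direct sum of the line bundles $\OO(\epsilon_{1},\dots,\epsilon_{a})$ with $\epsilon_{i}\in\{0,1\}$. It generates $\Perf((\PP^{1})^{a})$, which contains the structure sheaf $\OO_{b}$ of every point $b$. We regard $p$ as a map to $X$, and put
$$G=\RR p_{*}f^{*}L,\qquad E_{b}=\RR p_{*}\LL f^{*}\OO_{b}\in\langle G\rangle.$$
Over the open subset of $Z$ where $p$ is an isomorphism, the support of $E_{b}$ is $f^{-1}(b)$. We take for $U$ the part of this open subset lying over the open set of $(\PP^{1})^{a}$ found above, and $E=E_{f(x)}$.
\hfill $\Box$ \\

Theorem \ref{ti2} is the case $Z=X$ of theorem \ref{t1} and proposition \ref{p3}.

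\section{Existence of generators}

\subsection{Coherent complexes}

We will use the following d\'evissage. Let $T\subset X$ be a closed analytic subset with irreducible components $T_{i}$. A coherent sheaf supported on $T$ is killed by a power of the product of the ideals of the $T_{i}$. It therefore has a finite filtration whose quotients are direct images from the reduced spaces $T_{i}$. Consequently, if each $D^{b}(T_{i},\alpha)$ has a generator, then the direct images of these generators generate all the objects of $D^{b}(X,\alpha)$ with support in $T$.

\begin{thm}\label{t2}
For a proper analytic space $X$, the following conditions are equivalent.
\begin{enumerate}
\item $D^{b}(X)$ has a generator.
\item $D^{b}(X)$ is generated by fewer than $|k|$ objects.
\item Every subvariety of $X$ is Moishezon.
\end{enumerate}
\end{thm}

\textit{Proof:} Clearly $(1)$ implies $(2)$, and $(2)$ implies $(3)$ by corollary \ref{c1}. We deduce $(1)$ from $(3)$ by induction on $m=\dim X$. By d\'evissage we may assume that $X$ is irreducible and reduced.

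Form the diagram (\ref{e3}) for $Z=X$. Since $a(X)=m$, the map $f$ is generically finite. Let $r:\widetilde{X}\to B$ be the first map in its Stein factorization. The space $B$ is finite over $(\PP^{1})^{m}$, so by GAGA it is an integral projective scheme and its coherent sheaves are algebraic. Choose a dense regular Zariski open subset $B^{\circ}\subset B$ over which $r$ is an isomorphism. Choose also a nowhere dense closed analytic subset $T\subset X$ which contains $p(r^{-1}(B\setminus B^{\circ}))$ and outside of which $p$ is an isomorphism.

By \cite{bv}, $\Perf(B)$ has a generator $G_{B}$. By induction and d\'evissage, one object $G_{T}$ generates all the objects of $D^{b}(X)$ with support in $T$. We claim that
$$G=\RR p_{*}\LL r^{*}G_{B}\oplus G_{T}$$
generates $D^{b}(X)$.

Let $F$ be a coherent sheaf on $X$, and put $H=p^{*}F\oplus p^{*}F[1]$, where $p^{*}$ is not derived. The complex $\RR r_{*}H$ has bounded coherent cohomology, so it is perfect on $B^{\circ}$. It has the form $C\oplus C[1]$. By the extension theorems for perfect complexes and their morphisms \cite[5.2.2, 5.2.3]{tt}, there is a perfect complex $P$ on $B$ and a morphism $P\to\RR r_{*}H$ which is an isomorphism on $B^{\circ}$. By adjunction we obtain morphisms
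$$\RR p_{*}\LL r^{*}P\longrightarrow\RR p_{*}H\longleftarrow F\oplus F[1]$$
in $D^{b}(X)$, both of which are isomorphisms outside of $T$. The left hand term and the two cones lie in $\langle G\rangle$. Hence so does $F$, which proves the claim.
\hfill $\Box$

\begin{rmk}
\emph{Over $\C$, Artin's theorem \cite[Thm. 7.3]{ar} states that a compact complex space whose reduced irreducible components are Moishezon is the analytification of a proper algebraic space. Conversely, all the subvarieties of such an analytification are algebraic, hence Moishezon. So condition $(3)$ means that $X$ is algebraic. In the rigid case our conclusion is condition $(3)$ itself. The analogue of Artin's theorem is the subject of B. Conrad's manuscript \cite{co2}, which we neither use nor reprove.}
\end{rmk}

\subsection{Twisted perfect complexes}

In this subsection $k=\C$, and all tensor products are derived. For a proper algebraic space $\XX$ over $\C$ we use the following three results.

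\begin{enumerate}
\item[(a)] Analytification is a symmetric monoidal equivalence of $\infty$-categories $\Perf(\XX)\simeq\Perf(\XX^{an})$. This follows from GAGA for coherent complexes \cite{py}, since perfectness can be checked after a faithfully flat extension of local rings.

\item[(b)] For $\beta\in H^{2}_{et}(\XX,\Gm)$, the twisted quasi-coherent derived category has a compact generator with support $\XX$, and its compact objects are the perfect ones. For schemes this is \cite[Thm. 3.7]{to}; for algebraic spaces see \cite[\S 9]{hr}. By \cite{ne}, any compact generator generates $\Perf(\XX,\beta)$ in our sense.

\item[(c)] Let $\mathcal{B}$ be a derived Azumaya algebra on $\XX$, that is an algebra in $\Perf(\XX)$ with support $\XX$ such that $\mathcal{B}\otimes\mathcal{B}^{op}\to\RR\mathcal{E}nd(\mathcal{B})$ is an equivalence. A \emph{splitting} of $\mathcal{B}$ is a $\mathcal{B}$-module $M$, perfect over $\OO$, such that $\mathcal{B}\to\RR\mathcal{E}nd(M)$ is an equivalence. Splittings exist \'etale locally, and they form a torsor under the stack $\mathbb{Z}\times B\Gm$ of shifted line bundles \cite[Prop. 1.14, Cor. 2.12]{to}.
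\end{enumerate}

\begin{thm}\label{t3}
Let $X$ be a compact complex space and $\alpha\in H^{2}(X,\OO_{X}^{*})$. The following conditions are equivalent.
\begin{enumerate}
\item $\Perf(X,\alpha)$ has a generator.
\item $\Perf(X,\alpha)$ is generated by fewer than $2^{\aleph_{0}}$ objects.
\item There are a proper algebraic space $\XX$ and a class $\beta\in H^{2}_{et}(\XX,\Gm)$ such that $(X,\alpha)\simeq(\XX^{an},\beta^{an})$.
\end{enumerate}
\end{thm}

\textit{Proof:} Clearly $(1)$ implies $(2)$. Assume $(2)$. By corollary \ref{c1} and Artin's theorem we have $X=\XX^{an}$, and there is an object $G\in\Perf(X,\alpha)$ with support $X$. The algebra $\RR\mathcal{E}nd(G)$ is untwisted and perfect. By (a) it is the analytification of an algebra $\mathcal{B}$ in $\Perf(\XX)$. The two conditions defining a derived Azumaya algebra can be checked after analytification, and they hold for the endomorphisms of a perfect complex with full support. So $\mathcal{B}$ is a derived Azumaya algebra.

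By (c), the stack of splittings of $\mathcal{B}$ modulo shifts is a $\Gm$-gerbe on $\XX$. Let $\gamma$ be its class. In the same way, the analytic splittings of $\RR\mathcal{E}nd(G)$ modulo shifts form an $\OO_{X}^{*}$-gerbe $\mathcal{P}$ on $X$. Indeed $G$ provides local splittings, and by Morita theory two splittings differ by an invertible complex. Analytification of splittings is a morphism of gerbes compatible with the bands, so $\mathcal{P}$ has class $\gamma^{an}$. On the other hand, $L\mapsto G\otimes L$ is a morphism from the gerbe of $\alpha^{-1}$-twisted line bundles to $\mathcal{P}$, again compatible with the bands. Such a morphism is an equivalence. Thus $\alpha$ is $\gamma^{an}$ or its inverse, according to the sign convention for twisted sheaves, and $(3)$ follows.

Assume $(3)$. By (b), choose compact generators $G\in\Perf(\XX,\beta)$ and $P\in\Perf(\XX)$, with $G$ of support $\XX$. We claim that $P\otimes G^{\vee}\otimes G$ is a compact generator of the untwisted quasi-coherent derived category. If $F$ is right orthogonal to all of its shifts, then $G\otimes G^{\vee}\otimes F=0$, because $P$ is a compact generator. On an affine scheme, a perfect complex with full support generates the structure sheaf \cite[Lem. 3.14]{th}. Applying this to $G\otimes G^{\vee}$ on an affine \'etale cover gives $F=0$, as claimed. In particular
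$$\OO_{\XX}\in\langle P\otimes G^{\vee}\otimes G\rangle.$$
Now let $E\in\Perf(X,\alpha)$. The complex $E\otimes(G^{\vee})^{an}$ is untwisted, so by (a) it is isomorphic to $M^{an}$ for some $M\in\Perf(\XX)$. Tensoring the last relation with $E$ gives
$$E\in\langle(P\otimes M\otimes G)^{an}\rangle.$$
Since $P\otimes M\otimes G$ lies in $\Perf(\XX,\beta)=\langle G\rangle$, we conclude that $E\in\langle G^{an}\rangle$.
\hfill $\Box$

\section{Applications and complements}

\subsection{Categorical criteria for algebraicity}

The existence of a generator passes along any exact functor whose image generates the target. This gives criteria in which no enhancement, kernel or linearity is required.

\begin{cor}\label{c2}
Let $X$ be a proper analytic space, and let $\mathcal{D}$ be $D^{b}(X)$ or $\Perf(X)$. Assume one of the following.
\begin{enumerate}
\item $\mathcal{D}$ is equivalent, as a triangulated category, to the category of perfect modules over a dg-algebra or a ring spectrum.
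\item $\mathcal{D}$ has finite Rouquier dimension.
\item $\mathcal{D}$ is equivalent to a Verdier quotient, or to a semi-orthogonal component, of the category of perfect complexes on a quasi-compact and quasi-separated scheme.
\end{enumerate}
Then every subvariety of $X$ is Moishezon. If $k=\C$, the space $X$ is algebraic.
\end{cor}

\textit{Proof:} In each case $\mathcal{D}$ has a generator, so corollary \ref{c1} applies.
\hfill $\Box$ \\

On a space which is not algebraic, we can still describe the points reached by a countably generated subcategory.

\begin{cor}\label{c3}
Let $X$ be a compact complex space and $\Sigma\subset X$ a subset. The sheaves $\OO_{x}$, $x\in\Sigma$, all lie in one countably generated thick subcategory of $D^{b}(X)$ if and only if $\Sigma$ is contained in a countable union of Moishezon subvarieties.
\end{cor}

\textit{Proof:} Sufficiency follows from theorem \ref{t2} applied to each of these subvarieties. For necessity we show, by induction on $\dim Z$, that $\Sigma\cap Z$ is contained in countably many Moishezon subvarieties for every subvariety $Z$. This is clear if $Z$ is Moishezon. Otherwise theorem \ref{t1} places $\Sigma\cap Z$ in countably many subvarieties of smaller dimension.
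\hfill $\Box$

\begin{rmk}\label{r1}
\emph{Theorem \ref{t2} fails for weak generators, that is for objects $G$ such that $\RR\Hom(G,E)=0$ implies $E=0$ in $D^{b}(X)$. Let $X$ be a connected compact manifold of dimension at least $2$ whose proper subvarieties are points, such as a very general torus, and let $G=\OO_{X}\oplus\OO_{x}$. If $\RR\Hom(\OO_{x},E)=0$, then the support of $E$ avoids $x$ and is therefore finite. If moreover $\RR\Gamma(X,E)=0$, then $E=0$. So $G$ is a weak generator, although $a(X)=0$.}
\end{rmk}

\subsection{Twisted coherent complexes}

We finish with the counterpart of theorem \ref{t3} for coherent complexes.

\begin{cor}\label{c4}
Let $X$ be a compact complex space, $\alpha\in H^{2}(X,\OO_{X}^{*})$, and $\pi:Y\to X_{red}$ a resolution of singularities. Then $D^{b}(X,\alpha)$ has a generator if and only if $X$ is algebraic and $\pi^{*}\alpha$ is a torsion class.
\end{cor}

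\textit{Proof:} Consider the following condition, which passes to closed subspaces.
\begin{center}
$(*)$\quad There is an $\alpha$-twisted coherent sheaf $F$ with support $X$.
\end{center}
It implies that $\pi^{*}\alpha$ is torsion. Indeed, on a connected component of $Y$ the sheaf $\pi^{*}F$ has some rank $n>0$, and the reflexive hull of its $n$-th exterior power is a line bundle twisted by $\pi^{*}\alpha^{n}$. If $D^{b}(X,\alpha)$ has a generator, then corollary \ref{c1} shows that $X$ is algebraic, and that the sum of the cohomology sheaves of the generator satisfies $(*)$. This proves necessity.

Suppose now that $X$ is algebraic and that $\pi^{*}\alpha$ is torsion. Then $Y$ is algebraic. The class $\pi^{*}\alpha$ comes from $H^{2}(Y,\mu_{n})$ for some $n$, so it is algebraic by the comparison theorem for \'etale cohomology. By theorem \ref{t3}, the category $D^{b}(Y,\pi^{*}\alpha)=\Perf(Y,\pi^{*}\alpha)$ has a generator $G_{Y}$. The direct image of the sum of its cohomology sheaves satisfies $(*)$.

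It remains to show that $D^{b}(X,\alpha)$ has a generator whenever $X$ is algebraic and satisfies $(*)$. We use induction on the dimension, and by d\'evissage we may assume $X$ irreducible and reduced. As we have just seen, $(*)$ provides a generator $G_{Y}$ on a resolution. Let $T$ be a nowhere dense closed analytic subset outside of which $\pi$ is an isomorphism. For any twisted coherent sheaf $F'$, the cone of $F'\to\RR\pi_{*}\pi^{*}F'$ has support in $T$, and $\RR\pi_{*}\pi^{*}F'$ lies in $\langle\RR\pi_{*}G_{Y}\rangle$. The induction hypothesis for the components of $T$ completes the proof.
\hfill $\Box$

\end{document}
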